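\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[A dichotomy for solutions stable outside a disc]
{A dichotomy for solutions of anisotropic and quasilinear equations in the plane which are stable outside a disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded Lipschitz solutions of $-\dv(\nabla\Phi(\nabla u))=f(u)$ in $\R^2$ which are stable outside a disc, for instance solutions of finite Morse index. The operator may be anisotropic and quasilinear, and $f$ is any smooth function with simple zeros. No symmetry is assumed. We prove that the energy in every disc of radius $R$ is at most $CR$. We deduce that $u$ is either small [it converges exponentially to a constant] or large [it has a finite, positive number of ends and its energy grows exactly linearly]. For the Allen--Cahn equation, linear growth and finiteness of the ends are a theorem of Wang and Wei. Our proof uses neither a monotonicity formula nor a reduction to the Toda system.
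\end{abstract}

\maketitle

\section{Introduction and main results}

We study the behavior at infinity of solutions of
\begin{equation}\label{eq}
-\dv\big(\nabla\Phi(\nabla u)\big)=f(u)\quad\mbox{ in }\R^2
\end{equation}
under the following standing assumptions.
\begin{enumerate}
\item[(A1)] $\Phi=B\circ H$. Here $H$ is a norm on $\R^2$ which is smooth and satisfies $D^2(H^2)>0$ away from the origin, and $B\in C^\infty([0,\infty))$ satisfies $B(0)=B'(0)=0$ and $B''>0$.
\item[(A2)] $f\in C^\infty(\R)$, and $f'\neq0$ at every zero of $f$.
\end{enumerate}
The class (A1) contains the Laplacian, the Finsler Laplacians ($B(t)=t^2/2$) and the mean curvature operator. Condition (A2) holds for generic $f$. It allows any number of wells, of equal or different depths.

By a \emph{solution} we mean a weak solution $u\in W^{1,\infty}(\R^2)$. Let $a=D^2\Phi(\nabla u)$. If $D^2\Phi(0)$ does not exist, we replace it by a fixed positive definite matrix. We call $u$ \emph{stable outside a disc} if there is $R_0\geq1$ such that
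$$Q(v):=\int_{\R^2}\big(a\nabla v\cdot\nabla v-f'(u)v^2\big)\,dx\geq0\qquad\forall v\in C^1_c(\{|x|>R_0\}).$$
The \emph{Morse index} of $u$ is the supremum of the dimensions of the subspaces of $C^1_c(\R^2)$ on which $Q$ is negative definite.

For radial solutions of $-\Delta u=f(u)$, the picture is complete. Building on \cite{CC,V1}, Villegas \cite{V2} showed that those which are stable outside a ball fall into two classes, small and large, with sharp exponents. Without symmetry, Dupaigne and Farina \cite{DF} obtained Liouville theorems and decay estimates when $f\geq0$. Huang, Zhou and Zou \cite{HZZ} recently proved interior estimates and Liouville theorems for stable solutions with sign-changing $f$.

When $f$ changes sign, a phenomenon with no radial counterpart appears: transition layers may run off to infinity. In the plane, a solution which is stable everywhere has at most one layer, because it is one-dimensional \cite{BCN,D,FSV}. If it is only stable outside a disc, the main difficulty is to bound the number of layers. Wang and Wei \cite{WW} did this for the Allen--Cahn equation, proving that finite Morse index implies linear energy growth and finitely many ends. Their proof rests on curvature estimates obtained from the Toda system which governs the interaction of neighboring layers. The corresponding energy bound is now known in all dimensions \cite{GJ}; see also \cite{Chan,Liu} for stable solutions in $\R^3$.

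These results on layers concern the Laplacian with a balanced double well potential. For the operators in (A1) there are gradient bounds of Modica type \cite{CGS,CFV}, but in general there is no monotonicity formula. As far as we know, no bound on the number of layers was available for them. Our first result provides one.

\begin{theorem}\label{energy}
Let $u$ be a solution of (\ref{eq}) which is stable outside a disc. Then there exist a primitive $W$ of $-f$ and a constant $C$ such that
$$\int_{B_R(x)}\big(|\nabla u|^2+|W(u)|\big)\leq CR\qquad\forall x\in\R^2,\ \forall R>0.$$
\end{theorem}

This leads to a dichotomy in the spirit of \cite{V2}, without symmetry.

\begin{theorem}\label{dichotomy}
Let $u$ and $W$ be as in Theorem \ref{energy}. Then exactly one of the following holds.

\smallskip
$(S)$ There are a zero $c$ of $f$ with $f'(c)<0$ and $M,\delta>0$ such that
$$|u(x)-c|\leq Me^{-\delta|x|}\qquad\forall x\in\R^2.$$

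$(L)$ The limit values of $u$ at infinity fill an interval $[c_0,c_k]$. In it, $W$ is positive except at finitely many points $c_0<\dots<c_k$, $k\geq1$, where $W=f=0$ and $f'<0$. If $t\in[c_0,c_k]$ and $W(t)>0$, then outside a large disc $\{u=t\}$ is the union of a finite, positive number of disjoint smooth curves. Each of them meets every large circle $\{|x|=R\}$ exactly once, at an angle which tends to $\pi/2$. Moreover, for some $M>0$ and all large $R$,
$$M^{-1}R\leq\int_{B_R}|\nabla u|^2\leq MR .$$
\end{theorem}

\begin{corollary}\label{morse}
Every solution of (\ref{eq}) with finite Morse index has at most linear energy growth and satisfies either $(S)$ or $(L)$.
\end{corollary}

These results do not give the whole nonradial theory which \cite{V2} suggests. They are two-dimensional, and we have not been able to remove (A2).

Let us describe the proof. The stress-energy tensor of $u$ has a potential $V:\R^2\to\R^2$, which jumps by a definite amount across each layer. Thus a bound on $V$ is a bound on the number of layers. Along the nodal set of a derivative $u_e=\partial_eu$, one component $Z$ of $V$ varies only at the rate of the Modica function $P$. We show that $P$ is so small at infinity that $Z$ maps the nodal set onto a set of finite Lebesgue measure. Hence $Z$ omits arbitrarily large values on the nodal set. An omitted value gives a barrier, and stability forbids zeros of $u_e$ behind it.

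Several ingredients are known. The function $P$ goes back to \cite{M}. For the Laplacian, $V$ encodes the Hamiltonian identities of Gui \cite{G}; see also \cite{W}. The equation for the angle of the gradient is used in \cite{HN}, and Lemma \ref{gain} starts from the inequality of Sternberg and Zumbrun \cite{SZ}. Lemma \ref{nodal} is the Liouville argument of \cite{BCN}, which was applied to nodal domains in \cite{WW}. The new steps are the estimates of Subsection \ref{size} and the argument of Subsection \ref{growth}.

\section{Proof of the main results}

From now on $u$ is a solution which is stable in $\{|x|>R_0\}$. The constants $C,c>0$ may depend on $u$, $\Phi$ and $f$, and $A\simeq A'$ means $cA\leq A'\leq CA$.

By (A1), $\nabla\Phi$ is Lipschitz and strongly monotone on bounded sets, so $a$ is bounded and uniformly elliptic. By standard theory \cite{GT}, $u\in C^{1,\alpha}_{loc}\cap H^2_{loc}$, $u$ is smooth where $\nabla u\neq0$, and every derivative $u_e$ is a weak solution of
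\begin{equation}\label{lin}
-\dv(a\nabla v)=f'(u)v .
\end{equation}
The inequalities of Caccioppoli and Harnack and the H\"older estimate of De Giorgi hold for (\ref{lin}) on balls of bounded radius, with constants independent of the center.

We put $w=|\nabla u|$ and $q=\nabla\Phi(\nabla u)$. Where $w>0$ we write $\nu=\nabla u/w=(\cos\theta,\sin\theta)$. The quantity $w|\nabla\theta|$, which is at most $|D^2u|$, is set equal to $0$ on $\{w=0\}$. Let $W'=-f$, $b(t)=tB'(t)-B(t)$ and
$$P=W(u)-b(H(\nabla u)).$$
Note that $b(H(\nabla u))=q\cdot\nabla u-\Phi(\nabla u)\simeq w^2$. The additive constant in $W$ is fixed in Lemma \ref{infinity}. Finally, $p^\perp=(-p_2,p_1)$.

\subsection{Preliminary lemmas}

\begin{lemma}\label{potential}
There is $V\in C^1(\R^2;\R^2)$ such that
\begin{equation}\label{dV}
dV=q\,du+P\,dx .
\end{equation}
Moreover, on $\{w>0\}$ we have $\dv(w^2a\nabla\theta)=0$ and
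\begin{equation}\label{conj}
|\nabla P|\leq Cw^2|\nabla\theta|,\qquad dP\wedge d\theta=w^2\,a\nabla\theta\cdot\nabla\theta\;dx_1\wedge dx_2 .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.}
Write $u_i=\partial_iu$. Since $W'(u)=\dv q$, we have $\partial_iP=u_i\dv q-\nabla u\cdot\partial_iq$ almost everywhere. That is,
$$\partial_1P=u_1\partial_2q_2-u_2\partial_1q_2,\qquad\partial_2P=u_2\partial_1q_1-u_1\partial_2q_1 .$$
These identities say that the continuous forms $q_i\,du+P\,dx_i$ are closed, which gives $V$. Since $\partial_iq=a\nabla u_i$ and $w^2\nabla\theta=u_1\nabla u_2-u_2\nabla u_1$, they also read $\nabla P=-w^2(a\nabla\theta)^\perp$. The remaining claims follow. \qed

\medskip
Let $\eta_R$ be equal to $1$ in $B_R$, to $2-\log|x|/\log R$ in $B_{R^2}\setminus B_R$, and to $0$ elsewhere. Then $\int|\nabla\eta_R|^2\to0$ as $R\to\infty$. We denote by $Q(\cdot,\cdot)$ the bilinear form of $Q$. It satisfies the Cauchy--Schwarz inequality on $H^1$ functions with compact support in $\{|x|>R_0\}$.

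\begin{lemma}\label{nodal}
For each direction $e$, every component of $\{u_e\neq0\}$ meets $\overline{B_{2R_0}}$.
\end{lemma}

\noindent\textbf{Proof.}
Suppose that a component $D$ does not, and let $v=|u_e|$ in $D$ and $v=0$ elsewhere. Testing the equation of $u_e$ with $v\eta_R^2$ gives
$$Q(v\eta_R)=\int v^2\,a\nabla\eta_R\cdot\nabla\eta_R\longrightarrow0 .$$
By the Cauchy--Schwarz inequality, $Q(v,\chi)=0$ for all $\chi\in C^1_c(\{|x|>R_0\})$. So $v$ is a nonnegative solution of (\ref{lin}) in $\{|x|>R_0\}$ which vanishes on an annulus. Harnack's inequality gives $v\equiv0$, a contradiction. \qed

\begin{lemma}\label{gain}
For $\rho\geq2R_0$ we have
\begin{equation}\label{tail}
\int_{\{|x|>2\rho\}}w^2|\nabla\theta|^2\leq\frac{C}{\rho^2}\int_{B_{2\rho}}w^2 .
\end{equation}
Moreover, there are $r\in(0,1)$ and a function $g\in L^1(\R^2)$, $g\geq w^2|\nabla\theta|^2$, such that
\begin{equation}\label{harnack}
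\sup_{B_r(y)}w\leq C\sup_{B'}w+C\Big(\frac1{|B'|}\int_{B_{2r}(y)}g\Big)^{1/2}
\end{equation}
whenever $|y|\geq4R_0+2$ and $B'\subset B_r(y)$ is a ball.
\end{lemma}

\noindent\textbf{Proof.}
For Lipschitz $\eta$ with compact support, (\ref{lin}) gives $Q(u_1\eta)+Q(u_2\eta)=\int w^2a\nabla\eta\cdot\nabla\eta$. Writing $\nabla u$ in polar form, we obtain
$$Q(w\eta)+\int\eta^2w^2\,a\nabla\theta\cdot\nabla\theta=\int w^2\,a\nabla\eta\cdot\nabla\eta .$$
Take $\eta=\eta_R\min\{1,(|x|/\rho-1)^+\}$. Then $Q(w\eta)\geq0$, and letting $R\to\infty$ proves (\ref{tail}).

For $\rho=2R_0$ we also find that $Q(w\eta)$ stays bounded as $R\to\infty$. Hence
$$|Q(w,\chi)|^2\leq CQ(\chi)\leq C\|\chi\|_{H^1}^2\qquad\forall\chi\in C^1_c(\{|x|>4R_0\}).$$
So there are $F\in L^2(\R^2;\R^2)$ and $F_0\in L^2(\R^2)$ with $Q(w,\chi)=\int(F\cdot\nabla\chi+F_0\chi)$ for all such $\chi$. We put $g=|F|^2+F_0^2+w^2|\nabla\theta|^2$.

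Choose $r$ so small that $Q$ is coercive on $H^1_0(B_{2r}(y))$, uniformly in $y$. Let $h$ solve (\ref{lin}) in $B_{2r}(y)$ with $h-w\in H^1_0(B_{2r}(y))$. Then $\|h-w\|_{H^1}^2\leq C\int_{B_{2r}(y)}g$. By the maximum principle, $h\geq u_e$ for every unit vector $e$, and so $h\geq w$. Harnack's inequality now gives
$$\sup_{B_r(y)}w\leq\sup_{B_r(y)}h\leq\frac{C}{|B'|}\int_{B'}h ,$$
and (\ref{harnack}) follows. \qed

\begin{lemma}\label{limits}
Let $|x_j|\to\infty$, $\varepsilon_j>0$, $s\in\R$ and $v_j=(u(x_j+\cdot)-s)/\varepsilon_j$. Assume that $v_j$ is bounded in $C^1(\overline{B_1})$ and that $\varepsilon_j^{-2}\int_{B_R(x_j)}g\to0$ for every $R$. Then a subsequence converges in $C^1_{loc}(\R^2)$ to a function $v$. Either $v$ is constant, or it depends only on $x\cdot n$ for some unit vector $n$ and has no critical point.
\end{lemma}

\noindent\textbf{Proof.}
Applying (\ref{harnack}) along chains of balls, with $B'$ of radius $r/4$, we see that $\nabla v_j$ is locally bounded. Its components solve translates of (\ref{lin}), so they are locally equicontinuous. This gives the limit $v$.

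Passing to the limit in (\ref{harnack}) and then shrinking $B'$, we obtain $\sup_{B_r(y)}|\nabla v|\leq C|\nabla v(y)|$ for every $y$. So $\nabla v$ vanishes everywhere or nowhere. In the second case, the gradients of $\nabla v_j/|\nabla v_j|$ tend to $0$ in $L^2_{loc}$, because $w^2|\nabla\theta|^2\leq g$. Hence $\nabla v/|\nabla v|$ is constant. \qed

\medskip
We call \emph{profile} any $C^1_{loc}$ limit of translates $u(x_j+\cdot)$ with $|x_j|\to\infty$. Let $\W$ be the set of constant profiles.

\begin{lemma}\label{infinity}
The set $\W$ is finite and nonempty, and $f(c)=0$, $f'(c)<0$ for $c\in\W$. Every nonconstant profile is one-dimensional, has no critical point, and joins two consecutive points of $\W$.

After adding a constant to $W$, we have $P(x)\to0$ as $|x|\to\infty$. Moreover, there are a compact interval $I$ and $R_1$ such that $u(x)\in I$ for $|x|\geq R_1$ and
\begin{equation}\label{quadratic}
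W(s)\simeq\dist(s,\W)^2\qquad\forall s\in I .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.}
Profiles solve (\ref{eq}), so $f=0$ on $\W$. By (A2), $\W$ is finite. If $c\in\W$, stability gives $f'(c)\int\chi^2\leq C\int|\nabla\chi|^2$ for all $\chi\in C_c^1(\R^2)$. Hence $f'(c)\leq0$, and $f'(c)<0$ by (A2).

By Lemma \ref{limits} with $\varepsilon_j=1$ and $s=0$, a nonconstant profile $v$ is a bounded function of one variable with no critical point. Its two limits are again profiles, so they belong to $\W$. The function $W(v)-b(H(\nabla v))$ is constant, and it equals the value of $W$ at either limit. Thus all limit values of $P$ at infinity lie in the finite set $W(\W)$. They form a connected set, so $P$ has a limit, which we normalize to be $0$.

Now $W(v)=b(H(\nabla v))$ for every profile $v$. Hence $W=0$ on $\W$, and $W>0$ on the range of every nonconstant profile. The limit values of $u$ at infinity form a compact interval, on which $W$ is therefore positive except at the nondegenerate minima $\W$. We take for $I$ a small neighborhood of this interval. \qed

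\subsection{The size of $P$}\label{size}

We first study the set where $w^2\leq2P$. One should think of it as the bottom of the valleys between layers of opposite orientation.

\begin{lemma}\label{valleys}
There is $R_2\geq R_1+2$ such that the set
$$\F=\{|x|\geq R_2:\ w^2\leq2P\}$$
is covered by balls $B_1(x_j)$, $x_j\in\F$, satisfying
$$\sum_jm_j<\infty,\qquad\mbox{where }\ m_j=\sup_{B_2(x_j)}\big(w^2+W(u)\big).$$
\end{lemma}

\noindent\textbf{Proof.}
We claim that there are $\rho$ and $C$ such that
\begin{equation}\label{claim}
\sup_{B_2(x)}\big(w^2+W(u)\big)\leq C\int_{B_\rho(x)}g
\end{equation}
whenever $|x|$ is large and $w(x)^2\leq2P(x)$. The lemma then follows by taking a maximal $1$-separated subset of $\F$.

Suppose that (\ref{claim}) fails at points $y_j$, with $|y_j|\to\infty$ and $\rho=C=j$. Since $w(y_j)^2\leq2P(y_j)\to0$, Lemma \ref{infinity} shows that, along a subsequence, $u(y_j+\cdot)$ converges to a constant $c\in\W$. Hence $\varepsilon_j=\sup_{B_2(y_j)}(w+|u-c|)$ is positive and tends to $0$. Lemma \ref{limits} applies to $v_j=(u(y_j+\cdot)-c)/\varepsilon_j$. The limit $v$ is not identically zero and solves
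$$B''(0)\dv\big(H(\nabla v)\nabla H(\nabla v)\big)=W''(c)v,\qquad W''(c)>0 .$$
So $v$ is not constant. Therefore
$$v=\alpha e^{kx\cdot n}+\beta e^{-kx\cdot n},\qquad k^2=\frac{W''(c)}{B''(0)H(n)^2},$$
and $\alpha\beta\leq0$ because $v$ has no critical point. It follows that
$$\varepsilon_j^{-2}P(y_j)\longrightarrow\tfrac12W''(c)v(0)^2-\tfrac12B''(0)H(\nabla v(0))^2=2W''(c)\alpha\beta\leq0 .$$
This contradicts $2\varepsilon_j^{-2}P(y_j)\geq|\nabla v_j(0)|^2\to|\nabla v(0)|^2>0$. \qed

\medskip
At a critical point with $|x|\geq R_2$ we have $P=W(u)\geq0$, so the point belongs to $\F$. Hence $u$ is smooth and $w>0$ on the open set
$$\Omega=\{|x|>R_2+1\}\setminus\F .$$
We fix a Lipschitz function $0\leq\eta\leq1$ which vanishes in $B_{R_2}$ and equals $1$ outside $B_{R_2+1}$. We shall use that $|\dv\nu|\leq|\nabla\theta|$.

\begin{lemma}\label{positive}
$\displaystyle\int_{\Omega\cap\{P>0\}}\Big(\frac{P^2}{w^2}+P|\nabla\theta|\Big)<\infty$.
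\end{lemma}

\noindent\textbf{Proof.}
By (\ref{quadratic}), $W^{-3/2}$ has a primitive $\gamma$ on $I\setminus\W$ with $|\gamma|\leq C/W$. For $\lambda>0$ let $\Pi=(P-\lambda)^+$. It has compact support, since $P\to0$. On $\{P>0\}$ let $\zeta=\zeta_0(w^2/P)$, where $0\leq\zeta_0\leq1$ is smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The vector field
$$X=\eta\,\zeta\,\Pi^2\gamma(u)\,\nu$$
is Lipschitz, with compact support in $\{w^2\geq P\geq\lambda\}$. On this support, $\Pi\leq P\leq W(u)\simeq w^2$.

We now examine the terms in the identity $\int\dv X=0$. All constants are independent of $\lambda$.
\begin{itemize}
\item Differentiating $\gamma(u)$ gives $\eta\zeta\Pi^2W(u)^{-3/2}w\geq c\,\eta\zeta\Pi^2/w^2$.
\item By (\ref{conj}), the terms with $\nabla\Pi$ and $\dv\nu$ are bounded by $C\eta\zeta\Pi|\nabla\theta|$.
\item The term with $\nabla\eta$ has bounded integral.
\item The term with $\nabla\zeta$ is supported in $\F$. There $|\nabla\zeta|\leq Cw|D^2u|/P$, so this term is bounded by $Cw|D^2u|$. By Caccioppoli's inequality, its integral is at most $C\sum_jm_j$.
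\end{itemize}
Therefore
$$\int\eta\zeta\frac{\Pi^2}{w^2}\leq C+C\int\eta\zeta\,\Pi|\nabla\theta|\leq C+\frac12\int\eta\zeta\frac{\Pi^2}{w^2}+C\int w^2|\nabla\theta|^2 .$$
The last integral is finite by (\ref{tail}). Letting $\lambda\to0$ bounds the integral of $P^2/w^2$. The integral of $P|\nabla\theta|$ is then finite by the Cauchy--Schwarz inequality. \qed

\medskip
If the wells of $W$ have different depths, Modica's inequality $P\geq0$ may fail. The next lemma takes its place.

\begin{lemma}\label{negative}
$\displaystyle\int_{\Omega\cap\{P<0\}}\Big(\frac{|P|^{5/2}}{w^2}+|P||\nabla\theta|\Big)<\infty$.
\end{lemma}

\noindent\textbf{Proof.}
For $\lambda>0$ let now $\Pi=(-P-\lambda)^+$, which again has compact support. Where $P<0$ and $|x|\geq R_2$, we have $w^2\simeq W(u)+|P|$. In particular $w>0$ and $W(u)+\Pi\leq Cw^2$ there.

For $\delta>0$, the form $\eta\big((\Pi+\delta)^{1/2}-\delta^{1/2}\big)d\theta$ is Lipschitz with compact support, so its differential has integral zero. Using (\ref{conj}) and letting $\delta\to0$, we obtain
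\begin{equation}\label{weighted}
\int_{\{\Pi>0\}}\eta\,\frac{w^2|\nabla\theta|^2}{\Pi^{1/2}}\leq C\int|\nabla\eta|\,\Pi^{1/2}|\nabla\theta|\leq C\int|\nabla\eta|\,|D^2u|\leq C .
\end{equation}

Fix $s_0\in I$. For $s\in I$ and bounded $\tau\geq0$, put
$$G(s,\tau)=\int_{s_0}^s\Big(\tau^{3/2}+\frac{\tau^{5/2}}{(W(t)+\tau)^{3/2}}\Big)dt .$$
By (\ref{quadratic}), $\int_I(W+\tau)^{-3/2}\leq C/\tau$ and $\int_I(W+\tau)^{-5/2}\leq C/\tau^2$. Hence $|G|\leq C\tau^{3/2}$ and $|\partial_\tau G|\leq C\tau^{1/2}$. Since $w$ is bounded, we also have
$$w\,\partial_sG(u,\Pi)\geq c\big(w^2\Pi^{3/2}+\Pi^{5/2}/w^2\big).$$
Let $J=\int\eta\,(w^2\Pi^{3/2}+\Pi^{5/2}/w^2)$, which is finite. The identity $\int\dv(\eta\,G(u,\Pi)\,\nu)=0$, together with (\ref{conj}) and (\ref{weighted}), gives
$$J\leq C+C\int\eta\,\Pi^{1/2}w^2|\nabla\theta|\leq C+CJ^{1/2}.$$
So $J\leq C$. By (\ref{weighted}) and the Cauchy--Schwarz inequality, $\int\eta\,\Pi|\nabla\theta|\leq CJ^{1/2}\leq C$. It remains to let $\lambda\to0$. \qed

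\medskip
Let $E=\int_{B_R(x)}w^2$, with $R\geq1$. The last three lemmas and H\"older's inequality give
\begin{equation}\label{PL1}
\int_{B_R(x)}|P|\leq C+CE^{1/2}+C\Big(\int_{B_R(x)}w^{4/3}\Big)^{3/5}\leq C+CE^{1/2}+C(ER)^{2/5},
\end{equation}
with $C$ independent of $x$ and $R$.

\subsection{Energy growth}\label{growth}

Given a unit vector $e$, let $\xi$ be the unit vector which is orthogonal to $\nabla H(e^\perp)$ and satisfies $\xi\cdot e>0$. It exists because $e^\perp\cdot\nabla H(e^\perp)>0$. Since $H$ is even, $\xi\cdot\nabla\Phi(p)=0$ for every multiple $p$ of $e^\perp$.

Write $\nabla u=p+\tau\xi$, with $p$ parallel to $e^\perp$ and $\tau=u_e/(\xi\cdot e)$. The strong monotonicity of $\nabla\Phi$ gives $\tau\,\xi\cdot q\geq c\tau^2$. We set
$$Z=\xi\cdot V,\qquad\Gamma_e=\{u_e=0\}.$$
It follows from (\ref{dV}) that
\begin{equation}\label{Z}
\nabla Z=P\xi\ \mbox{ on }\Gamma_e,\qquad\qquad\partial_eZ\geq c\,u_e^2-|P|\ \mbox{ in }\R^2 .
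\end{equation}

\begin{proposition}\label{bounded}
For almost every direction $e$, the function $Z$ is bounded on $\Gamma_e$.
\end{proposition}

\noindent\textbf{Proof.}
\emph{Step 1. For almost every $e$, the set $Z(\Gamma_e)\subset\R$ has finite measure.}

The set $Z(\overline{B_{R_2+1}})$ is bounded. On $B_1(x_j)$ we have $|DV|\leq Cm_j$, so $Z(\F)$ has measure at most $C\sum_jm_j$.

In $\Omega$, the sets $\Gamma_e$ are the level sets of $\theta$ modulo $\pi$. By Sard's theorem, $\Gamma_e\cap\Omega$ is a smooth one-dimensional manifold for almost every $e$. By (\ref{Z}), the measure of its image under $Z$ is at most $\int_{\Gamma_e\cap\Omega}|P|\,d\mathcal H^1$. By the coarea formula and Lemmas \ref{positive} and \ref{negative},
$$\int_{S^1}\int_{\Gamma_e\cap\Omega}|P|\,d\mathcal H^1\,de=2\int_\Omega|P||\nabla\theta|<\infty .$$
This proves Step 1.

\emph{Step 2.} Fix such an $e$. By Step 1 we can choose $s>\max_{\overline{B_{2R_0}}}Z$ with $s\notin Z(\Gamma_e)$. We show that $Z<s$ on $\Gamma_e$. The lower bound is obtained in the same way.

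Suppose that $x_0\in\Gamma_e$ and $Z(x_0)>s$. Let $O$ be the component of $\{Z>s\}$ containing $x_0$. Let $U$ be the component of $\R^2\setminus\overline O$ containing $\overline{B_{2R_0}}$. In the plane, every component of the complement of a closed connected set has connected boundary \cite[Ch.~II, \S4]{Wi}. Thus $\partial U$ is connected. Since $\partial U\subset\partial O\subset\{Z=s\}$, the function $u_e$ does not vanish on $\partial U$. Say that it is positive there.

A component of $\{u_e<0\}$ cannot meet $\partial U$. By Lemma \ref{nodal} it meets $U$, so it is contained in $U$. Hence $u_e\geq0$ in $O$. Since $u_e(x_0)=0$, Harnack's inequality gives $u_e\equiv0$ in $O$, and thus on $\partial O$. This contradicts the choice of $s$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{energy}.}
For $R\leq1$ the estimate is trivial. Let $R\geq1$, let $e$ be as in Proposition \ref{bounded}, and let $\ell$ be a chord of $B_R(x)$ parallel to $e$.

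On a segment of $\ell$ where $u_e$ does not vanish, $u$ is monotone, so $\int u_e^2\leq\|w\|_\infty\operatorname{osc}u$. Between the first and the last zero of $u_e$ on $\ell$, if there are any, we integrate the inequality in (\ref{Z}) and use Proposition \ref{bounded}. Altogether,
$$\int_\ell u_e^2\leq C+C\int_\ell|P| .$$
We integrate over all such chords, and add the resulting estimates for two independent directions. By (\ref{PL1}), the quantity $E=\int_{B_R(x)}w^2$ satisfies
$$E\leq CR+CE^{1/2}+C(ER)^{2/5}.$$
Hence $E\leq CR$. Inserting this in (\ref{PL1}) gives
\begin{equation}\label{smallP}
\int_{B_R(x)}|P|\leq CR^{4/5}.
\end{equation}
Since $|W(u)|\leq|P|+Cw^2$, the proof is complete. \qed

\subsection{Proofs of Theorem \ref{dichotomy} and Corollary \ref{morse}}

Suppose that $\W=\{c_0<\dots<c_k\}$ with $k\geq1$. Choose $t_i\in(c_{i-1},c_i)$ and let $\Sigma=\bigcup_i\{u=t_i\}$.

Near a distant point of $\Sigma$, the solution is close to a nonconstant profile, and hence has uniform smooth bounds. So $\Sigma$ is a smooth curve outside a large disc, and $w\geq c$ in a tubular neighborhood of uniform width. There, interior estimates for $\dv(w^2a\nabla\theta)=0$ bound the curvature $\kappa$ of $\Sigma$ by local $L^2$ norms of $w|\nabla\theta|$. By Theorem \ref{energy} and (\ref{tail}), for large $R$,
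\begin{equation}\label{curves}
\mathcal H^1\big(\Sigma\cap(B_{2R}\setminus B_R)\big)\leq CR,\qquad\int_{\Sigma\setminus B_R}\kappa^2\,d\mathcal H^1\leq\frac CR .
\end{equation}

\begin{lemma}\label{straight}
As $x\in\Sigma$ tends to infinity, the oscillation of the unit tangent on the two arcs of $\Sigma$ of length $|x|/2$ which start at $x$ tends to $0$.
\end{lemma}

\noindent\textbf{Proof.}
Let $R_j\to\infty$. By (\ref{curves}), in a small disc $D$ around any point other than the origin, $\Sigma/R_j$ consists of a bounded number of arcs which are bounded in $H^2$. Along a subsequence they converge in $C^1$ to arcs $\gamma_1,\dots,\gamma_m$ of class $H^2$, listed with repetitions. It suffices to prove that every $\gamma_l$ is straight.

We first show that the levels close to a well $c\in\W$ carry little energy. Fix $\delta_0$ such that $f(s)(s-c)\leq0$ for $|s-c|\leq\delta_0$, and let $\delta<\delta_0/2$. Let $\psi$ be the continuous function with $\psi(s)=s-c$ for $|s-c|\leq\delta$, $\psi(s)=0$ for $|s-c|\geq\delta_0$, and $\psi$ affine on the two remaining intervals. Testing (\ref{eq}) with $\psi(u)$ times a cutoff at scale $R\geq1$ and using Theorem \ref{energy}, we get
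\begin{equation}\label{wells}
\int_{B_R\cap\{|u-c|\leq\delta\}}w^2\leq C\delta R .
\end{equation}

Let $\varphi\in C^1_c(D)$ and $\varphi_j=\varphi(\cdot/R_j)$. The form (\ref{dV}) is closed, so (\ref{smallP}) gives $\int q\,(\nabla u^\perp\cdot\nabla\varphi_j)\to0$. With $\tau=\nu^\perp$, the coarea formula turns this into
$$\int_\R dt\int_{\{u=t\}}B'(H(\nabla u))\,\nabla H(\nu)\,\partial_\tau\varphi_j\,d\mathcal H^1\longrightarrow0 .$$
By (\ref{wells}), the levels within $\delta$ of $\W$ contribute $O(\delta)$.

Now let $t\in[c_{i-1}+\delta,c_i-\delta]$. By Lemma \ref{infinity}, the distant part of $\{u=t\}$ is a normal graph over $\{u=t_i\}$, with bounded height and with slope tending to $0$. On it, $H(\nabla u)\to b^{-1}(W(t))$. These statements are uniform in $t$. Letting $j\to\infty$ and then $\delta\to0$, we find
$$\sum_l\sigma_l\int_{\gamma_l}\nabla H(\nu)\,\partial_\tau\varphi\,d\mathcal H^1=0 .$$
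Here $\sigma_l=\int_{c_{i-1}}^{c_i}B'(b^{-1}(W(t)))\,dt>0$ if $\gamma_l$ comes from the level $t_i$. After an integration by parts, this says that the measure $\sum_l\sigma_l\,\partial_\tau\big(\nabla H(\nu)\big)\,\mathcal H^1|_{\gamma_l}$ vanishes in $D$.

Two $H^2$ arcs have the same tangent line and the same curvature vector at $\mathcal H^1$-almost every common point. Also, $\partial_\tau(\nabla H(\nu))$ does not depend on the orientation, because $\nabla H$ is odd. So no cancellation is possible in the sum, and $\partial_\tau(\nabla H(\nu))=0$ almost everywhere on each $\gamma_l$. Since $D^2H(\nu)\tau\neq0$ by (A1), each $\gamma_l$ has zero curvature. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{dichotomy}.}
The alternatives clearly exclude each other. We distinguish two cases.

\begin{itemize}
\item Case $\W=\{c\}$.

By Lemma \ref{infinity}, $u\to c$ at infinity. Outside a large disc, $v=u-c$ solves $\dv(\tilde a\nabla v)=\mu v$, where $\tilde a=\int_0^1D^2\Phi(t\nabla u)\,dt$ is uniformly elliptic and $\mu\simeq1$. Test this equation with $v\phi^2$, where $\phi$ is a fixed inner cutoff times $\exp(\delta\min\{|x|,2R-|x|\})$ and $\delta$ is small. Letting $R\to\infty$ gives $\int v^2e^{2\delta|x|}<\infty$. The local boundedness estimate then yields $(S)$.

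\item Case $\W=\{c_0<\dots<c_k\}$, $k\geq1$.

The first assertions in $(L)$ follow from Lemma \ref{infinity}. Choose the $t_i$ so that the given level $t$ is one of them.

Start at a distant point $x\in\Sigma$, in a tangent direction which makes an angle $\phi\leq\pi/2$ with $x$. After a length $|x|/2$ we reach a point $x'$, with a new angle $\phi'$. Comparing with a straight line by means of Lemma \ref{straight}, we get
$$|x'|\geq1.1\,|x|,\qquad\phi'<\pi/2,\qquad\sin\phi'\leq0.9\sin\phi+o(1).$$
By iteration, this branch of $\Sigma$ stays outside $B_{|x|/2}$, goes to infinity, and becomes radial.

In particular, if $\Sigma$ is tangent at $x$ to the circle of radius $|x|$, both branches from $x$ go to infinity. Then $x$ lies on a complete curve whose points of tangency with these circles form a compact set. By the length bound in (\ref{curves}), there are only finitely many such curves.

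Thus, outside a large disc, $\Sigma$ is transversal to all circles centered at the origin. It is therefore a finite union of disjoint curves parametrized by the radius, and each of them becomes radial. At least one lies in $\{u=t\}$, because $u$ takes values near both $c_0$ and $c_k$ arbitrarily far away. The tubular neighborhood of this curve gives the lower bound on the energy. Theorem \ref{energy} gives the upper bound. \qed
\end{itemize}

\medskip
\noindent\textbf{Proof of Corollary \ref{morse}.}
If $u$ were not stable outside any disc, we could find infinitely many test functions with disjoint supports and $Q<0$. The Morse index would then be infinite. So Theorems \ref{energy} and \ref{dichotomy} apply. \qed

\section{Optimality of the main results and final remarks}

The Laplacian already shows that both alternatives occur and that the linear bound is optimal.

\begin{example}
Let $\Phi(p)=|p|^2/2$.
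\begin{enumerate}
\item[(a)] For $f(s)=s^3-s$, the ground state is stable outside a disc and satisfies $(S)$.
\item[(b)] For $f(s)=s-s^3$, the function $\tanh(x_1/\sqrt2)$ is stable and satisfies $(L)$.
\item[(c)] For the same $f$, the nonconstant periodic solutions depending only on $x_1$ have quadratic energy growth. So stability cannot be dropped.
\item[(d)] For $f(s)=\sin s$, the solutions $u(x_1)$ with $u'^2=2\cos u+4$ are Lipschitz and stable, and have quadratic energy growth. So the boundedness of $u$ cannot be dropped.
\end{enumerate}
\end{example}

\noindent\textbf{Proof.}
In (a) the solution tends to $0$, and $f'(0)<0$. In (b) and (d), $\partial_1u$ is a solution of (\ref{lin}) which does not vanish, and this implies stability. The claims about the energy are immediate. \qed

\medskip
\textbf{Remark 1.} The constant in Theorem \ref{energy} does not depend on the disc. For the Allen--Cahn equation, such uniformity is usually deduced from the growth at infinity by the monotonicity formula. Here it comes directly from Proposition \ref{bounded}.

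\medskip
\textbf{Remark 2.} Some condition like (A2) is needed for the exponential rate in $(S)$. The radial examples of \cite[Remark 2]{V2} are stable outside a disc and decay like $|x|^\alpha$ for any $\alpha<0$. We do not know whether Theorem \ref{energy} holds for every $f\in C^1(\R)$. The main obstacle is Lemma \ref{valleys}, which uses that the wells are nondegenerate.

\medskip
\textbf{Remark 3.} In case $(L)$ we have proved that each end becomes radial. We have not proved that its direction converges, which is known for the Allen--Cahn equation \cite{WW}.

\begin{thebibliography}{99}

\bibitem{BCN} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997).

\bibitem{CC} X. Cabr\'e, A. Capella, \emph{On the stability of radial solutions of semilinear elliptic equations in all of $\R^n$}, C. R. Math. Acad. Sci. Paris 338 (2004).

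\bibitem{CGS} L. Caffarelli, N. Garofalo, F. Segala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994).

\bibitem{Chan} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{CFV} M. Cozzi, A. Farina, E. Valdinoci, \emph{Gradient bounds and rigidity results for singular, degenerate, anisotropic partial differential equations}, Comm. Math. Phys. 331 (2014).

\bibitem{D} E. N. Dancer, \emph{Stable and finite Morse index solutions on $\R^n$ or on bounded domains with small diffusion}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem{DF} L. Dupaigne, A. Farina, \emph{Classification and Liouville-type theorems for semilinear elliptic equations in unbounded domains}, Anal. PDE 15 (2022).

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, \emph{Bernstein and De Giorgi type problems: new results via a geometric approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 7 (2008).

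\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{G} C. Gui, \emph{Hamiltonian identities for elliptic partial differential equations}, J. Funct. Anal. 254 (2008).

\bibitem{GJ} C. Gui, J. Jin, Y. Liu, K. Wang, J. Wei, M. Zhao, \emph{Finite Morse index solutions of the Allen--Cahn equation I: Natural energy growth in every dimension}, arXiv:2612.20838.

\bibitem{HN} F. Hamel, N. Nadirashvili, \emph{A Liouville theorem for the Euler equations in the plane}, Arch. Ration. Mech. Anal. 233 (2019).

\bibitem{HZZ} L.-H. Huang, Y. Zhou, W. Zou, \emph{Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities}, arXiv:2610.21641.

\bibitem{Liu} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

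\bibitem{M} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998).

\bibitem{V1} S. Villegas, \emph{Asymptotic behavior of stable radial solutions of semilinear elliptic equations in $\R^N$}, J. Math. Pures Appl. 88 (2007).

\bibitem{V2} S. Villegas, \emph{Dichotomy of stable radial solutions of $-\Delta u=f(u)$ outside a ball}, arXiv:1404.1722.

\bibitem{W} K. Wang, \emph{Some remarks on the structure of finite Morse index solutions to the Allen--Cahn equation in $\R^2$}, arXiv:1506.00499.

\bibitem{WW} K. Wang, J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{Wi} R. L. Wilder, \emph{Topology of Manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.

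\end{thebibliography}

\end{document}
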